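\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Gap}{\mathcal{G}_\varepsilon}
\newcommand{\Def}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ep}{{\textstyle\bigwedge}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[A sharp logarithmic estimate of the degree]{A sharp logarithmic estimate of the degree of fractional Sobolev mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

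\begin{document}

\begin{abstract}
We determine, up to constant factors, the least critical Sobolev energy of every homotopy class of nonzero degree between closed simply connected four-manifolds. If the target has $b^+\geq4$ or $b^-\geq4$, the answer is not a power law: for every $s\in(0,1]$,
\begin{equation*}
\inf_{g\simeq f}\,[g]_{W^{s,4/s}}^{4/s}\approx |f^*|^2+|\deg f|\log|\deg f|,
\end{equation*}
where $f^*$ is the map induced on $H^2$. The underlying logarithmic improvement of the Bourgain--Brezis--Mironescu degree estimate holds, and is optimal, for targets with large cohomology in every dimension $m\geq4$. The proof combines a commutator estimate for closed forms, summed over all scales, with a branching construction for Hopf invariants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Linear and power estimates}
Let $M$ and $N$ be closed connected oriented Riemannian manifolds of dimension $m\geq2$, with $N$ isometrically embedded in $\R^\ell$. The critical Sobolev energies of a map $f\colon M\to N$ are $\En_1(f):=\int_M|Df|^m$ and, for $s\in(0,1)$,
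\begin{equation*}
\En_s(f):=[f]_{W^{s,m/s}}^{m/s}=\iint_{M\times M}\frac{|f(x)-f(y)|^{m/s}}{\dist(x,y)^{2m}}\,\dd x\,\dd y.
\end{equation*}
We also consider, for $\varepsilon>0$, the gap potential
\begin{equation*}
\Gap(f):=\iint_{|f(x)-f(y)|>\varepsilon}\frac{\dd x\,\dd y}{\dist(x,y)^{2m}}.
\end{equation*}
Since $N$ is bounded, the inequalities of Chebyshev and of Gagliardo--Nirenberg \cite{BrM18} give
\begin{equation}\label{eq:chain}
\Gap(f)\lesssim\En_s(f)\lesssim\En_1(f)\qquad\text{for }s\in(0,1].
\end{equation}
The constants in $\lesssim$ and $\approx$ may depend on $M$, $N$, $s$ and $\varepsilon$, but never on the map.

For maps $\Sp^m\to\Sp^m$, Bourgain, Brezis and Mironescu \cite{BBM05} proved that
\begin{equation}\label{eq:linear}
|\deg f|\lesssim\En_s(f)\qquad\text{for every }s\in(0,1],
\end{equation}
and Bourgain, Brezis and Nguyen \cite{BBN05} replaced $\En_s$ by $\Gap$. Van Schaftingen \cite{VS20} obtained such linear estimates for maps between closed manifolds. For the Hopf degree of maps $\Sp^{4n-1}\to\Sp^{2n}$ the energy has to be raised to the power $\frac{4n}{4n-1}$. This was shown by Rivi\`ere \cite{R98} for $n=s=1$ and by Schikorra and Van Schaftingen \cite{SVS20} for $s\geq1-\frac1{4n}$; see \cite{PS23} for other rational homotopy invariants. For the Brouwer and Hopf degrees of maps between spheres, these powers are attained by explicit examples \cite{SVS20}.

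For other targets even \eqref{eq:linear} need not give the true cost of the topology. The analogous question for the Lipschitz constant goes back to Gromov \cite[Chapter~2]{G99}. Berdnikov and Manin \cite{BM22} found that $L$-Lipschitz self-maps of the connected sum $\#_k\mathbb{CP}^2$ can have degree of order $L^4$ when $k\leq3$, but not when $k\geq4$. In the second case Berdnikov, Guth and Manin \cite{BGM24} showed that the largest degree $d(L)$ satisfies
\begin{equation}\label{eq:BGM}
L^4(\log L)^{-4}\lesssim d(L)\lesssim L^4(\log L)^{-1/2}.
\end{equation}
We solve the problem for the critical energies, with matching upper and lower bounds.

\subsection*{Logarithmic estimates}
From now on $m\geq4$. Write $b_k$ for the Betti numbers and, when $4$ divides $m$, write $(b^+,b^-)$ for the signature of the intersection form of $N$. We say that $N$ has \emph{large cohomology} if at least one of the following holds:
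\begin{enumerate}
\item[(a)] $b_k(N)>\binom mk$ for some $k\in\{2,\dotsc,m-2\}$;
\item[(b)] $4$ divides $m$ and $\max(b^+,b^-)>\frac12\binom m{m/2}$.
\end{enumerate}
For $m=4$ this means that $\max(b^+,b^-)\geq4$.

\begin{theorem}\label{th:main}
Let $N$ have large cohomology and let $s\in(0,1]$. Then every continuous map $f\in W^{s,m/s}(M,N)$ satisfies
\begin{equation*}
|\deg f|\,\log\bigl(1+|\deg f|\bigr)\leq C(M,N,s)\,\En_s(f).
\end{equation*}
\end{theorem}

No assumption is made on the fundamental groups, and there is no threshold on $s$. The estimate is optimal in each dimension and for each $k$ in (a), see Proposition~\ref{pr:sums}.

For highly connected targets we can compute the cost of each individual class. When $m=2n$, let $|f^*|$ be the operator norm of $f^*\colon H^n(N;\R)\to H^n(M;\R)$, for fixed norms on these spaces.

\begin{theorem}\label{th:sharp}
Let $m=2n\geq4$, let $N$ be $(n-1)$-connected with $b_n(N)\geq1$, and let $s\in(0,1]$. If $f\colon M\to N$ is continuous and has degree $d\neq0$, then
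\begin{equation*}
\inf\bigl\{\En_s(g):g\in C^\infty(M,N),\ g^*=f^*\text{ on }H^n(N;\R)\bigr\}\approx\Theta(f),
\end{equation*}
where
\begin{equation*}
\Theta(f):=
\begin{cases}
|f^*|^2+|d|\log|d|&\text{if $N$ has large cohomology},\\
|f^*|^2&\text{otherwise}.
\end{cases}
\end{equation*}
If $b_1(M)=0$, the same holds for the infimum over the smooth maps homotopic to $f$.
\end{theorem}

This covers all homotopy classes of nonzero degree between closed simply connected four-manifolds, apart from the classical case where $N$ is a homotopy sphere and the least energy is of order $|d|$. For instance, a simply connected four-manifold has self-maps that act on $H^2$ as multiplication by any given integer $t\geq2$. Their least energy is of order $t^2$ on $\#_3\mathbb{CP}^2$, and of order $t^2\log t$ on $\#_4\mathbb{CP}^2$ or on a K3 surface.

Theorem~\ref{th:main} follows from an estimate by the gap potential, which applies to a wider class of targets.

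\begin{theorem}\label{th:gap}
Assume that $N$ has large cohomology, or that $b_1(N)=0$ and the graded algebra $H^*(N;\R)$ does not embed in $\Ep^*\R^m$. There is $\theta=\theta(N)\in(0,1]$, with $\theta=1$ in the first case, such that for every small enough $\varepsilon>0$ and every continuous $f\colon M\to N$ with $\Gap(f)<\infty$,
\begin{equation*}
|\deg f|\leq C(M,N,\varepsilon)\,\frac{E}{(\log E)^\theta},\qquad\text{where }E:=2+\Gap(f).
\end{equation*}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:gap}]
We may suppose that $d:=\deg f\neq0$. Then $\Gap(f)\gtrsim1$ by Proposition~\ref{pr:graph} below, so $E\lesssim\En_s(f)$ by \eqref{eq:chain}. Theorem~\ref{th:gap} gives $\log(1+|d|)\lesssim\log E$, and therefore
\begin{equation}\label{eq:theta}
|d|\,\bigl(\log(1+|d|)\bigr)^\theta\lesssim E\lesssim\En_s(f).
\end{equation}
For $\theta=1$ this is the claim.
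\end{proof}

The logarithm has the following origin. Averaging the pull-backs of closed forms at a given scale produces, at each point, a linear map from the cohomology of $N$ to $\Ep^*\R^m$. This map cannot be multiplicative where the averaged Jacobian is nonzero. A map of degree $d$ thus has a multiplicative defect of order $|d|$ at each of about $\log|d|$ scales. The commutator estimate of Proposition~\ref{pr:comm} shows that the energy controls the \emph{sum} of these defects. Conversely, a Hopf invariant $d$ on $\Sp^{m-1}$ can be split into two halves with energy $O(|d|)$, and $\log_2|d|$ rounds of splitting reduce it to units.

Several ideas are taken from earlier work. The obstruction coming from $\Ep^*\R^m$ appears in the work of Prywes \cite{P19} and Heikkil\"a and Pankka \cite{HP25} on quasiregular maps, and in \cite{BM22}. The plan of making it quantitative by Littlewood--Paley theory is due to \cite{BGM24}, where Theorem~\ref{th:gap} is proved with $\operatorname{Lip}(f)^m$ in place of $E$, for some positive exponent and without the condition on $b_1(N)$. Our construction is a relative of the self-similar maps of \cite{BGM24} and of the branched transport of Hopf singularities in \cite{B20}, and it relies on the linear null-homotopies of \cite{BM22}. The new points are the optimal exponent, the passage from Lipschitz bounds to all critical energies, and the matching construction in each class.

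In Section~\ref{s:gap} we reduce the fractional problem to a problem on differential forms. Theorem~\ref{th:gap} is proved in Section~\ref{s:log} and Theorem~\ref{th:sharp} in Section~\ref{s:sharp}. We first record some consequences and a limitation.

\begin{remark}
Theorem~\ref{th:main} improves the upper bound in \eqref{eq:BGM} to $L^4/\log L$; we do not claim that this is optimal for Lipschitz maps. A $K$-quasiregular map $f\colon M\to N$ satisfies $\En_1(f)\lesssim K\deg f$. So \eqref{eq:theta} gives $K\gtrsim(\log(1+\deg f))^\theta$ for the targets of Theorem~\ref{th:gap}. This is a quantitative counterpart, for closed domains, of the theorems of \cite{P19,HP25}.
\end{remark}

\begin{remark}
We do not determine the best $\theta$ when the cohomology is not large. An example to which only the second case of Theorem~\ref{th:gap} applies is $\#_k(\Sp^2\times\Sp^3)$ with $5\leq k\leq10$.
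\end{remark}

\section{Gap potentials and pull-backs of forms}\label{s:gap}

For $s<\frac m{m+1}$ the Jacobian of a bounded map into $\R^\ell$ is not controlled by $\En_s$, see \cite[Section~2]{SVS20}. We must therefore use that $f$ takes its values in $N$. As in \cite{BBM05,BBN05,VS20}, we extend $f$ by averaging and estimate the set where the extension is far from $N$. We then restrict the extension to a graph, made of paraboloids, that passes below this set.

\begin{proposition}\label{pr:graph}
Let $\varepsilon>0$ be small enough. For every continuous $f\colon M\to N$ there are a Lipschitz map $g\colon M\to N$ homotopic to $f$ and a continuous function $\rho\geq1$ on $M$ such that
\begin{equation*}
\int_M\rho^m\lesssim1+\Gap(f)\qquad\text{and}\qquad|g^*\omega|\lesssim\|\omega\|_{L^\infty}\,\rho^k\quad\text{a.e.}
\end{equation*}
for every smooth $k$-form $\omega$ on $N$ with $k\geq2$. Moreover, if $\deg f\neq0$, then $\Gap(f)\gtrsim1$.
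\end{proposition}

\begin{proof}
Take $\varepsilon$ so small that $6\varepsilon$ is less than the diameter of $N$ in $\R^\ell$, and that the nearest point projection $\Pi$ onto $N$ is smooth on the $3\varepsilon$-neighbourhood of $N$. Fix $t_0>0$ smaller than half the injectivity radius of $M$. Fix also a smooth function $\eta\geq0$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For $0<t\leq t_0$ put
\begin{equation*}
F(x,t):=\frac{\int_M\eta(\dist(x,y)/t)\,f(y)\,\dd y}{\int_M\eta(\dist(x,y)/t)\,\dd y}.
\end{equation*}
Then $|DF(x,t)|\lesssim1/t$, and $F(\cdot,t)\to f$ uniformly as $t\to0$. Let
\begin{equation*}
A:=\{(y,z):|f(y)-f(z)|>\varepsilon\},\qquad
\Sigma:=\{(x,t):\dist(F(x,t),N)\geq2\varepsilon\}.
\end{equation*}
Averaging the inequality $\dist(F(x,t),N)\leq|F(x,t)-f(z)|$ in $z$ gives
\begin{equation}\label{eq:dist}
\dist(F(x,t),N)\leq\varepsilon+Ct^{-2m}\,\bigl|A\cap(B_t(x)\times B_t(x))\bigr|.
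\end{equation}

For $j\geq0$ let $t_j:=2^{-j}t_0$, and let $X_j$ be a maximal $t_j$-separated subset of
\begin{equation*}
\{x\in M:(x,t)\in\Sigma\text{ for some }t\in(t_j/2,t_j]\}.
\end{equation*}
Each $X_j$ is finite, and it is empty for large $j$. The balls $B_{t_j}(a)$, $a\in X_j$, have bounded overlap. Hence \eqref{eq:dist} implies
\begin{equation}\label{eq:count}
\sum_j\#X_j\lesssim\sum_jt_j^{-2m}\,\bigl|\{(y,z)\in A:\dist(y,z)\leq2t_j\}\bigr|\lesssim\Gap(f).
\end{equation}

For $a\in X_j$ put $u_{j,a}(x):=1+\dist(x,a)/t_j$, and define
\begin{equation*}
h:=\min\Bigl\{t_0,\ \min_{j,a}\tfrac18t_j\,u_{j,a}^2\Bigr\},\qquad
\rho:=\max\Bigl\{1,\ \max_{j,a}t_j^{-1}u_{j,a}^{-3/2}\Bigr\}.
\end{equation*}
Since $\int_Mt_j^{-m}u_{j,a}^{-3m/2}\lesssim1$, the bound on $\int_M\rho^m$ follows from \eqref{eq:count}.

The function $h$ is positive and Lipschitz. If $(x,t)\in\Sigma$ and $t\in(t_j/2,t_j]$, then $u_{j,a}(x)\leq2$ for some $a\in X_j$, so $h(x)\leq t_j/2<t$. Thus $g(x):=\Pi(F(x,h(x)))$ is well defined and Lipschitz. The maps $\Pi(F(x,\lambda h(x)))$, $0\leq\lambda\leq1$, form a homotopy from $f$ to $g$.

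Let $\omega$ be a $k$-form with $\|\omega\|_{L^\infty}\leq1$. Outside $\Sigma$ write $(\Pi\circ F)^*\omega=\omega'+\dd t\wedge\omega''$, where $\omega'$ and $\omega''$ do not contain $\dd t$. Both are $O(t^{-k})$. The differential of $h$ therefore enters the pull-back only once:
\begin{equation*}
|g^*\omega|\lesssim h^{-k}(1+|Dh|).
\end{equation*}
Almost everywhere on $\{h=t_0\}$ the right-hand side is bounded. Almost everywhere on $\{h=\frac18t_ju_{j,a}^2\}$ we have $|Dh|\leq u_{j,a}$. Since $1-2k\leq-3k/2$ for $k\geq2$, on this set
\begin{equation*}
|g^*\omega|\lesssim t_j^{-k}u_{j,a}^{1-2k}\leq\rho^k.
\end{equation*}

Finally, suppose that $\Gap(f)$ is small. By \eqref{eq:count} all the $X_j$ are empty, so $h\equiv t_0$. Moreover $|F(x,t_0)-F(x',t_0)|\leq\varepsilon+C|A|\leq2\varepsilon$ for all $x,x'$. Then $\diam g(M)\leq6\varepsilon$, the map $g$ is not onto, and $\deg f=0$.
\end{proof}

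\section{Logarithmic degree estimates}\label{s:log}

Fix an even function $\varphi\in C_c^\infty(B_1)$ on $\R^m$ with $\varphi\geq0$ and $\int\varphi=1$. For any function $\psi$ write $\psi_j(x):=2^{jm}\psi(2^jx)$. Let $P_j\alpha:=\varphi_j*\alpha$, where the convolution acts on the coefficients of the form $\alpha$. We denote by $\mathcal M$ the Hardy--Littlewood maximal operator.

The failure of $P_j$ to be multiplicative is measured by
\begin{equation*}
K_j(\alpha,\beta):=P_j(\alpha\wedge\beta)-P_j\alpha\wedge P_j\beta.
\end{equation*}
This commutator is quadratic in the oscillations of $\alpha$ and $\beta$, as exploited in \cite{CET94}. For general forms a single fast oscillation contributes to $K_j$ at all coarser scales. For closed forms the div-curl structure \cite{CLMS93} prevents this.

\begin{proposition}\label{pr:comm}
Let $p,q\in(1,\infty)$ and $\frac1r=\frac1p+\frac1q\leq1$. If the forms $\alpha\in L^p(\R^m)$ and $\beta\in L^q(\R^m)$ are weakly closed in $B_3$, then
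\begin{equation*}
\Bigl\|\sum_{j\geq0}|K_j(\alpha,\beta)|\Bigr\|_{L^r(B_1)}\leq C(m,p,q)\,\|\alpha\|_{L^p}\|\beta\|_{L^q}.
\end{equation*}
\end{proposition}

\begin{proof}
Since $\varphi_1-\varphi$ has integral zero, we can write $\varphi_1-\varphi=\sum_{\nu=1}^m\partial_\nu\psi^\nu$ with $\psi^\nu\in C_c^\infty(B_1)$. As $\varphi$ is even, $\int\psi^\nu=-\int x_\nu(\varphi_1-\varphi)=0$. For $i\geq0$ set
\begin{equation*}
Q_i:=P_{i+1}-P_i,\qquad R_i\alpha:=\sum_\nu e_\nu\mathbin{\lrcorner}(\psi_i^\nu*\alpha).
\end{equation*}
The forms $\psi_i^\nu*\alpha$ are closed in $B_2$. By Cartan's formula, a closed form $\gamma$ satisfies $\partial_\nu\gamma=\dd(e_\nu\mathbin{\lrcorner}\gamma)$. Hence
\begin{equation}\label{eq:prim}
Q_i\alpha=2^{-i}\,\dd R_i\alpha\quad\text{and}\quad Q_i\beta=2^{-i}\,\dd R_i\beta\qquad\text{in }B_2.
\end{equation}

Define
\begin{equation*}
T_i\alpha(y):=|Q_i\alpha(y)|+|R_i\alpha(y)|+2^{-i}\sup_{B_{2^{-i}}(y)}|DP_i\alpha|,
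\qquad S\alpha:=\Bigl(\sum_{i\geq0}(T_i\alpha)^2\Bigr)^{1/2}.
\end{equation*}
By the embedding $W^{m,1}\subset L^\infty$ on balls, the last term of $T_i\alpha$ is at most
\begin{equation*}
C\sum_{1\leq|\kappa|\leq m+1}\mathcal M\bigl((\partial^\kappa\varphi)_i*\alpha\bigr)(y).
\end{equation*}
The kernels $\varphi_1-\varphi$, $\psi^\nu$ and $\partial^\kappa\varphi$ are smooth, compactly supported and of mean zero. The Littlewood--Paley inequality and the Fefferman--Stein vector-valued maximal inequality \cite[Chapters I and II]{S93} therefore give
\begin{equation}\label{eq:square}
\|S\alpha\|_{L^p}\lesssim\|\alpha\|_{L^p},\qquad\|S\beta\|_{L^q}\lesssim\|\beta\|_{L^q}.
\end{equation}

Now fix $x\in B_1$ and $j\geq0$, and subtract constant forms: $\tilde\alpha:=\alpha-P_j\alpha(x)$ and $\tilde\beta:=\beta-P_j\beta(x)$. Then $K_j(\alpha,\beta)(x)=P_j(\tilde\alpha\wedge\tilde\beta)(x)$. We have the telescoping identity, convergent in $L^1_{\mathrm{loc}}$,
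\begin{equation}\label{eq:tele}
\tilde\alpha\wedge\tilde\beta=P_j\tilde\alpha\wedge P_j\tilde\beta+\sum_{i\geq j}\bigl(Q_i\alpha\wedge P_{i+1}\tilde\beta+P_i\tilde\alpha\wedge Q_i\beta\bigr).
\end{equation}
On the ball $B:=B_{2^{-j}}(x)\subset B_2$, the mean value inequality bounds $|P_j\tilde\alpha|$ by the last term of $T_j\alpha$. Consequently, for $i\geq j$,
\begin{equation*}
\max\bigl(|P_i\tilde\alpha|,|P_{i+1}\tilde\alpha|\bigr)\leq\sum_{l=j}^iT_l\alpha\qquad\text{on }B,
\end{equation*}
and likewise for $\beta$. By \eqref{eq:prim} we have $Q_i\alpha\wedge P_{i+1}\tilde\beta=2^{-i}\,\dd(R_i\alpha\wedge P_{i+1}\tilde\beta)$ on $B$. Moving the derivative onto $\varphi_j$, we obtain
\begin{equation*}
\bigl|P_j(Q_i\alpha\wedge P_{i+1}\tilde\beta)(x)\bigr|\lesssim2^{j-i}\fint_BT_i\alpha\sum_{l=j}^iT_l\beta.
\end{equation*}
The terms $P_i\tilde\alpha\wedge Q_i\beta$ are treated symmetrically. The first term of \eqref{eq:tele} contributes at most $C\fint_BT_j\alpha\,T_j\beta$. Altogether,
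\begin{equation*}
|K_j(\alpha,\beta)(x)|\lesssim\fint_{B_{2^{-j}}(x)}G_j,\qquad
G_j:=\sum_{i\geq j}\sum_{l=j}^i2^{j-i}\,(T_i\alpha\,T_l\beta+T_l\alpha\,T_i\beta).
\end{equation*}
Summing first in $j$ and then using the Cauchy--Schwarz inequality,
\begin{equation*}
\sum_{j\geq0}G_j\leq2\sum_{0\leq l\leq i}2^{l-i}\,(T_i\alpha\,T_l\beta+T_l\alpha\,T_i\beta)\lesssim S\alpha\,S\beta.
\end{equation*}
So for every $\zeta\geq0$ in $L^{r'}(\R^m)$, Fubini's theorem gives
\begin{equation*}
\int_{B_1}\zeta\sum_{j\geq0}|K_j(\alpha,\beta)|\lesssim\int_{\R^m}\mathcal M\zeta\,S\alpha\,S\beta.
\end{equation*}
Since $r'\in(1,\infty]$, we conclude by H\"older's inequality, the maximal theorem and \eqref{eq:square}.
\end{proof}

The topology of $N$ enters through a finite-dimensional inequality, of the kind used in \cite[Section~2]{BGM24}. Let $H:=\bigoplus_{k=2}^mH^k(N;\R)$, and let $\mu\in H^m(N;\R)$ be the class of integral one. Fix a basis $\mathcal A$ of $\bigoplus_{k=2}^{m-2}H^k(N;\R)$ made of homogeneous elements, and write $k_a$ for the degree of $a\in\mathcal A$.

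\begin{lemma}\label{le:alg}
Under the assumptions of Theorem~\ref{th:gap} there is $\theta\in(0,1]$, equal to $1$ if $N$ has large cohomology, with the following property. Let $\sigma>0$, and let $\Phi\colon H\to\Ep^*\R^m$ be a degree-preserving linear map with $|\Phi(a)|\leq\sigma^{k_a}$ for all $a\in\mathcal A$. Put
\begin{equation*}
Z(a,b):=\Phi(a)\wedge\Phi(b)-\Phi(ab),\qquad
\Def:=\sum_{\substack{a,b\in\mathcal A\\k_a+k_b\leq m}}\sigma^{m-k_a-k_b}\,|Z(a,b)|.
\end{equation*}
Then $|\Phi(\mu)|\lesssim\Def+\sigma^{m(1-\theta)}\Def^\theta$.
\end{lemma}

\begin{proof}
After multiplying $\Phi$ by $\sigma^{-k}$ in degree $k$, we may assume that $\sigma=1$.

Suppose that (a) holds. Then $\Phi(a)=0$ for some unit vector $a\in H^k(N;\R)$. By Poincar\'e duality there is $b\in H^{m-k}(N;\R)$ with $ab=\mu$ and $|b|\lesssim1$. Since $Z$ is bilinear, $|\Phi(\mu)|=|Z(a,b)|\lesssim\Def$.

Suppose that (b) holds. Reversing the orientation of $N$ if necessary, we find a positive definite subspace $V\subset H^{m/2}(N;\R)$ with $\dim V>\frac12\binom m{m/2}$. The spaces $\Ep^\pm$ of self-dual and anti-self-dual forms have codimension $\frac12\binom m{m/2}$ in $\Ep^{m/2}\R^m$. So there are $a_\pm\in V$ with $\Phi(a_\pm)\in\Ep^\pm$ and $a_\pm^2=\mu$, and in particular $|a_\pm|\lesssim1$. Identifying $\Ep^m\R^m$ with $\R$, we have $\pm\Phi(a_\pm)\wedge\Phi(a_\pm)\geq0$. This means that
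\begin{equation*}
-Z(a_+,a_+)\leq\Phi(\mu)\leq-Z(a_-,a_-),
\end{equation*}
and again $|\Phi(\mu)|\lesssim\Def$.

Suppose finally that $b_1(N)=0$ and that $H^*(N;\R)$ does not embed in $\Ep^*\R^m$. Then $H$ is spanned by $\mathcal A$ and $\mu$, and $\mathcal A$ is not empty. By duality $\mu$ is a linear combination of products of two elements of $\mathcal A$, so $|\Phi(\mu)|\lesssim1+\Def$. This settles the case $\Def\geq1$. It also shows that the admissible maps $\Phi$ with $\Def\leq1$ form a compact semialgebraic set.

If $\Def=0$, then $\Phi$ extends to an algebra homomorphism on $H^*(N;\R)$. Its kernel is a nonzero graded ideal, which contains $\mu$ by duality. Thus $|\Phi(\mu)|$ vanishes wherever $\Def$ does. Both functions are continuous and semialgebraic. By the \L ojasiewicz inequality \cite[Corollary~2.6.7]{BCR98}, we have $|\Phi(\mu)|\lesssim\Def^\theta$ on this compact set for some $\theta\in(0,1]$.
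\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
Choose smooth closed forms $\omega_a$ on $N$ that represent the classes $a\in H$ and depend linearly on $a$. For $a,b\in\mathcal A$ with $k_a+k_b\leq m$, choose $\eta_{a,b}$ with
\begin{equation*}
\omega_a\wedge\omega_b-\omega_{ab}=\dd\eta_{a,b}.
\end{equation*}
The degree of $\eta_{a,b}$ lies between $3$ and $m-1$.

Let $g$ and $\rho$ be given by Proposition~\ref{pr:graph}, so that $\deg f=\int_Mg^*\omega_\mu$. Fix finitely many charts of $M$, each defined on a neighbourhood of $\overline B_3$, and a partition of unity subordinate to the images of $B_1$. It suffices to estimate $\int\chi\,g^*\omega_\mu$ in one chart, for a fixed $\chi\in C_c^\infty(B_1)$.

In this chart put $\alpha_a:=g^*\omega_a$ and $\gamma_{a,b}:=g^*\eta_{a,b}$. Extend these forms and $\rho$ by zero outside $B_3$. Since $g$ is Lipschitz, we have in the weak sense
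\begin{equation*}
\dd\alpha_a=0\quad\text{and}\quad\alpha_a\wedge\alpha_b-\alpha_{ab}=\dd\gamma_{a,b}\qquad\text{in }B_3.
\end{equation*}
Proposition~\ref{pr:graph} gives $\|\alpha_a\|_{L^{m/k_a}}\lesssim E^{k_a/m}$ for $a\in\mathcal A$, and $\|\alpha_\mu\|_{L^1}\lesssim E$.

Let $\sigma:=C_0\,(\mathcal M(\rho^{m-1}))^{1/(m-1)}$. The maximal theorem gives $\int\sigma^m\lesssim E$. If the constant $C_0$ is large enough, then by H\"older's inequality
\begin{equation*}
|P_j\alpha_a|\leq\sigma^{k_a},\qquad|\dd P_j\gamma_{a,b}|\leq2^j\sigma^{k_a+k_b-1}.
\end{equation*}
For $x\in B_1$ and $j\geq0$ we can thus apply Lemma~\ref{le:alg} to $\Phi(a):=P_j\alpha_a(x)$ and $\sigma(x)$. Call $\Def_j(x)$ the corresponding defect. Since
\begin{equation*}
Z(a,b)=\dd P_j\gamma_{a,b}(x)-K_j(\alpha_a,\alpha_b)(x),
\end{equation*}
we have
\begin{equation*}
\Def_j\lesssim2^j\sigma^{m-1}+\sum_{a,b}\sigma^{m-k_a-k_b}\,|K_j(\alpha_a,\alpha_b)|.
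\end{equation*}

Let $J:=\lceil\frac1{2m}\log_2E\rceil$, so that $J\geq1$ and $2^{2J}\leq4E^{1/m}$. We use H\"older's inequality and Proposition~\ref{pr:comm}, with $p=m/k_a$ and $q=m/k_b$, to get
\begin{equation*}
\sum_{j=J}^{2J-1}\int_{B_1}\Def_j\lesssim2^{2J}E^{\frac{m-1}m}+\sum_{a,b}\|\sigma\|_{L^m}^{m-k_a-k_b}\|\alpha_a\|_{L^{m/k_a}}\|\alpha_b\|_{L^{m/k_b}}\lesssim E.
\end{equation*}
Hence there is $j\geq J$ with $\int_{B_1}\Def_j\lesssim E/J$. For this $j$, Lemma~\ref{le:alg} and H\"older's inequality yield
\begin{equation*}
\int_{B_1}|P_j\alpha_\mu|\lesssim\frac EJ+E^{1-\theta}\Bigl(\frac EJ\Bigr)^\theta\lesssim\frac E{J^\theta}.
\end{equation*}
Finally $\|\chi-P_j\chi\|_{L^\infty}\lesssim2^{-j}\leq1/J$, and $\varphi$ is even. Therefore
\begin{equation*}
\Bigl|\int\chi\,\alpha_\mu\Bigr|\leq\Bigl|\int\chi\,P_j\alpha_\mu\Bigr|+\Bigl|\int(\chi-P_j\chi)\,\alpha_\mu\Bigr|\lesssim\frac E{J^\theta}.\qedhere
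\end{equation*}
\end{proof}

\section{Sharpness of the logarithmic estimates}\label{s:sharp}

In this section $N$ is either an $(n-1)$-connected manifold of dimension $m=2n$ with $b_n(N)\geq1$, or a connected sum of copies of $\Sp^k\times\Sp^{m-k}$ with $2\leq k\leq m-2$.

In both cases there are a finite wedge of spheres $W$, a class $\tau\in\pi_{m-1}(W)$, and a Lipschitz map $w\colon W\to N$ that extends to an orientation-preserving homotopy equivalence $W\cup_\tau e^m\to N$. In particular $w_*\tau=0$. The spheres have dimension $n$ in the first case, and dimensions $k$ and $m-k$ in the second.

We call \emph{elementary product} a Whitehead product $[\iota,\iota']\in\pi_{m-1}(W)$ of the inclusions of two spheres of $W$, possibly equal. In the second case $\tau$ is a signed sum of elementary products. In the first case the theorems of Hilton \cite{H55} and Serre show that:
\begin{itemize}
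\item $\pi_j(W)$ is finite for $n<j<m-1$;
\item the elementary products generate a subgroup of finite index in $\pi_{m-1}(W)$;
\item $\pi_m(W)$ is finite if $n\geq3$, while for $n=2$ the triple products $[\iota,[\iota',\iota'']]$ generate a subgroup of finite index in $\pi_4(W)$.
\end{itemize}

We use one result from quantitative homotopy theory.

\begin{theorem}[{\cite{BM22,BGM24}}]\label{th:null}
Let $Y$ be a finite wedge of spheres of dimensions at least $2$, or a closed $(n-1)$-connected $2n$-manifold, $n\geq2$, whose cohomology is not large. For $L\geq1$, every null-homotopic $L$-Lipschitz map $\Sp^j\to Y$ has a $C(Y,j)L$-Lipschitz extension to the ball.
\end{theorem}

Indeed, by \cite[Theorem~A]{BM22} this property holds for the spaces called scalable there, and these include wedges of spheres \cite[Theorem~B]{BM22}. The manifolds in the statement are formal \cite{M79}. Their intersection form embeds in the wedge pairing on $\Ep^n\R^{2n}$, so their real cohomology algebra embeds in $\Ep^*\R^{2n}$. They are therefore scalable by \cite[Theorem~C]{BGM24}.

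Let $Y$ be $W$ or $N$, and let $\gamma\in\pi_j(Y)$. We write $|\gamma|$ for the word length with respect to a fixed finite set of generators. We write $\|\gamma\|$ for the infimum of $\max_\nu\|\partial_\nu u\|_{L^\infty}$ over the Lipschitz representatives $u\colon([0,1]^j,\partial[0,1]^j)\to(Y,*)$. Placing two representatives in adjacent slabs, of widths proportional to their Lipschitz constants, shows that $\|\gamma+\gamma'\|\leq\|\gamma\|+\|\gamma'\|$.

If $v$ maps a $j$-simplex to $Y$, then $v\#\gamma$ denotes a map with the same boundary values, obtained by inserting $\gamma$ at an interior point. If $v$ is $L$-Lipschitz and $L\geq1$, we can take $v\#\gamma$ to be $C(L+\|\gamma\|)$-Lipschitz.

The next lemma collects the Lipschitz bounds for Hopf invariants that go back to Gromov \cite[Chapter~7]{G99}; see also \cite{R98} and \cite[Section~4]{SVS20}.

\begin{lemma}\label{le:hopf}
\leavevmode
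\begin{enumerate}
\item[(i)] For $\gamma\in\pi_j(Y)$ we have $\|\gamma\|\lesssim|\gamma|^{1/j}$.
\item[(ii)] For $d\in\Z$ we have $\|d\tau\|\lesssim|d|^{1/m}$.
\item[(iii)] Let $W$ be a wedge of $n$-spheres and $m=2n$. Then $\|\gamma\|\lesssim|\gamma|^{1/m}$ for $\gamma\in\pi_{m-1}(W)$. Conversely, the class $\gamma$ of an $L$-Lipschitz map $u\colon\Sp^{m-1}\to W$, $L\geq1$, satisfies $|\gamma|\lesssim L^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), place representatives of generators in $|\gamma|$ cells of a cubical grid of mesh comparable to $|\gamma|^{-1/j}$.

Let $[\iota,\iota']$ be an elementary product of spheres of dimensions $k$ and $m-k$. The class
\begin{equation*}
2^{im}[\iota,\iota']=[2^{ik}\iota,2^{i(m-k)}\iota']
\end{equation*}
is the composition of a fixed map $\Sp^{m-1}\to\Sp^k\vee\Sp^{m-k}$ with a map that is $C2^i$-Lipschitz, by (i). Expanding $|d|$ in base $2^m$ and using subadditivity, we get $\|d[\iota,\iota']\|\lesssim|d|^{1/m}$. By Euclidean division, $\|d\gamma\|\leq C(\gamma)|d|^{1/m}$ whenever a nonzero multiple of $\gamma$ is an integer combination of elementary products. Applied to $\tau$, this gives (ii). Applied to generators of $\pi_{m-1}(W)$, it gives the first part of (iii).

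For the converse, let $\omega_a$ be a form of integral one on the $a$-th sphere that vanishes near the base point. Choose $\eta_a$ with $\dd\eta_a=u^*\omega_a$ and $\|\eta_a\|_{L^2}\lesssim\|u^*\omega_a\|_{L^2}\lesssim L^n$. The Whitehead integrals \cite{W47}
\begin{equation*}
\int_{\Sp^{m-1}}\eta_a\wedge u^*\omega_b
\end{equation*}
are $O(L^m)$. They define homomorphisms on $\pi_{m-1}(W)$ which, up to nonzero factors, are the coordinates in a basis of $\pi_{m-1}(W)\otimes\R$ made of elementary products. Since the torsion subgroup is finite, $|\gamma|\lesssim L^m$.
\end{proof}

Let $Q:=[0,1]^m$. Fix two closed cubes $Q',Q''$ in its interior, with sides parallel to the axes and with disjoint projections on the first axis.

\begin{lemma}\label{le:pants}
Let $\Omega$ be $Q\setminus\operatorname{int}Q'$ or $Q\setminus\operatorname{int}(Q'\cup Q'')$, and let $u\colon\partial\Omega\to W$ be $L$-Lipschitz, $L\geq1$. Suppose that the class of $u|_{\partial Q}$ in $\pi_{m-1}(W)$ is the sum of the classes of $u$ on the boundaries of the inner cubes. Then $u$ has a $CL$-Lipschitz extension $\Omega\to W$.
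\end{lemma}

\begin{proof}
Join the lower face of each inner cube to the face $\{x_m=0\}$ of $Q$ by a vertical box. The map $u$ is given on the two ends of each box. Extend it over the box by contracting each end radially to its centre and joining the two resulting values by a shortest path in $W$. This extension is $CL$-Lipschitz.

The closure of the rest of $\Omega$ is bi-Lipschitz equivalent to a ball. As $W$ is simply connected, the class of the map on its boundary is the class on $\partial Q$ minus the inner classes, which is zero. Theorem~\ref{th:null} completes the extension.
\end{proof}

The logarithm arises in the next construction, where the scale invariance of the energy is essential.

\begin{proposition}\label{pr:fill}
Let $u\colon\partial Q\to W$ be an $L$-Lipschitz map of class $d\tau$, where $1\leq|d|\leq L^m$. Then $w\circ u$ has a Lipschitz extension $U\colon Q\to N$ with
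\begin{equation*}
\int_Q|DU|^m\lesssim L^m+|d|\log|d|.
\end{equation*}
\end{proposition}

\begin{proof}
By Lemma~\ref{le:hopf}(ii), for each integer $c\neq0$ we can fix a $C|c|^{1/m}$-Lipschitz map $u_c\colon\partial Q\to W$ of class $c\tau$. Let $I(c)$ be the infimum of $\int_Q|DU|^m$ over the Lipschitz extensions $U\colon Q\to N$ of $w\circ u_c$. It is finite because $w_*\tau=0$.

For $|c|\geq2$ put $c':=\lfloor c/2\rfloor$ and $c'':=c-c'$. Prescribe $u_c$ on $\partial Q$, and rescaled copies of $u_{c'}$ and $u_{c''}$ on $\partial Q'$ and $\partial Q''$. Lemma~\ref{le:pants} extends these data to the region between the cubes with Lipschitz constant $C|c|^{1/m}$. After composition with $w$, this extension has energy at most $C|c|$. We fill $Q'$ and $Q''$ with rescaled competitors for $I(c')$ and $I(c'')$. Rescaling does not change their energy, so
\begin{equation*}
I(c)\leq I(c')+I(c'')+C|c|.
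\end{equation*}
Note that $|c'|+|c''|=|c|$. Starting from $d$, the recursion reaches $\pm1$ after at most $\lceil\log_2|d|\rceil$ generations, and each generation costs at most $C|d|$. Thus $I(d)\lesssim|d|(1+\log|d|)$.

Finally, by Lemma~\ref{le:pants} we can connect $u$ on $\partial Q$ to a rescaled copy of $u_d$ on $\partial Q'$ with energy $O(L^m)$. Filling $Q'$ gives $U$.
\end{proof}

Lipschitz maps into $N$ can be approximated, uniformly and in $W^{1,m}$, by smooth maps into $N$. In view of \eqref{eq:chain}, it is therefore enough below to construct Lipschitz maps and to estimate $\En_1$.

\begin{proposition}\label{pr:sums}
Let $N$ be a connected sum of copies of $\Sp^k\times\Sp^{m-k}$, with $2\leq k\leq m-2$, and let $s\in(0,1]$. For every integer $t\geq2$ there is a smooth map $f_t\colon N\to N$ with
\begin{equation*}
\deg f_t=t^m\qquad\text{and}\qquad\En_s(f_t)\lesssim t^m\log t.
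\end{equation*}
\end{proposition}

When there are more than $\binom mk$ summands, $N$ has large cohomology, and these maps attain the bound of Theorem~\ref{th:main}.

\begin{proof}
Embed $Q$ in $N$, preserving the orientation. There is a Lipschitz homotopy equivalence $r\colon N\setminus\operatorname{int}Q\to W$ such that $r|_{\partial Q}$ has class $\tau$ and $w\circ r$ is homotopic to the inclusion. Let $\phi_t\colon W\to W$ be a $Ct$-Lipschitz map that sends each sphere of dimension $j$ to itself with degree $t^j$. The Whitehead product is bilinear, so $(\phi_t)_*\tau=t^m\tau$.

Extend $w\circ\phi_t\circ r$ over $Q$ by Proposition~\ref{pr:fill}. The resulting map has the required energy. It acts by $t^k$ on $H^k$ and by $t^{m-k}$ on $H^{m-k}$, so its degree is $t^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
The class $\mu$ is a product of two classes of degree $n$. So the action on $H^n$ determines the degree, and $1\leq|d|\lesssim|f^*|^2$.

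\emph{Step 1: the lower bound.} Let $g$ be smooth with $g^*=f^*$, and apply Proposition~\ref{pr:graph} to $g$. Pairing the pull-backs of closed $n$-forms with a fixed basis of $H^n(M;\R)$, we get
\begin{equation*}
|f^*|^2\lesssim\Bigl(\int_M\rho^n\Bigr)^2\lesssim\int_M\rho^m\lesssim\Gap(g)\lesssim\En_s(g).
\end{equation*}
Here we used that $\Gap(g)\gtrsim1$, because $d\neq0$. Together with Theorem~\ref{th:main}, this shows that $\Theta(f)\lesssim\En_s(g)$.

\emph{Step 2: concentrating the obstruction.} Choose $L\geq1$ with $L^m\approx|f^*|^2$ and $|d|\leq L^m$. Fix a smooth triangulation of $M$, with skeleta $M^j$. Orient its $m$-simplices by the orientation of $M$, and single out one of them, $\Delta_0$. Put $\Gamma:=\pi_{m-1}(W)$.

For $v\colon M^{m-1}\to W$, let $o(v)\in C^m(M;\Gamma)$ be the cochain that assigns to each $m$-simplex $\Delta$ the class of $v|_{\partial\Delta}$. For $e\in C^{m-1}(M;\Gamma)$, let $v\#e$ be obtained by inserting the values of $e$ into the $(m-1)$-simplices. By elementary obstruction theory,
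\begin{equation*}
o(v\#e)=o(v)+\delta e,
\end{equation*}
and $v\#e$ is homotopic to $v$ when $e$ is a coboundary. The size $|e|$ of a cochain is the largest word length of its values.

Cellular approximation in $W\cup_\tau e^m$ gives a map $f_0\colon M^{m-1}\to W$, constant on $M^{n-1}$, with $w\circ f_0\simeq f|_{M^{m-1}}$. Its obstruction is $o(f_0)=c\,\tau$, where $c$ is an integer $m$-cochain whose values sum to $d$. Such a cochain is cohomologous to $d\,\mathbf 1_{\Delta_0}$. Inserting multiples of $\tau$ does not change the homotopy class of $w\circ f_0$. We may therefore assume that
\begin{equation}\label{eq:obs}
o(f_0)=d\tau\,\mathbf 1_{\Delta_0}.
\end{equation}
This identity is preserved by homotopies of $f_0$.

\emph{Step 3: the lower skeleta.} The restriction of $f_0$ to $M^n$ is described by a cocycle with values in $\pi_n(W)$. Its real cohomology class has norm at most $C|f^*|\approx L^n$. Since $H^n(M;\pi_n(W))$ is finitely generated, the cocycle is cohomologous to one of size $O(L^n)$. By Lemma~\ref{le:hopf}(i) and the homotopy extension property, we can deform $f_0$ so that it is $CL$-Lipschitz on $M^n$.

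Suppose that $f_0$ is $CL$-Lipschitz on $M^j$, where $n\leq j\leq m-2$. Its restriction to the boundary of each $(j+1)$-simplex is null-homotopic. By Theorem~\ref{th:null}, $f_0|_{M^j}$ has a $CL$-Lipschitz extension $v\colon M^{j+1}\to W$, with a larger constant $C$. On each $(j+1)$-simplex, $f_0$ and $v$ differ by an element of $\pi_{j+1}(W)$.

If $j+1<m-1$, this group is finite. We insert these elements into $v$, and then deform $f_0$ so that it is $CL$-Lipschitz on $M^{j+1}$. At the last stage, $j=m-2$, we are left with a $CL$-Lipschitz map $v\colon M^{m-1}\to W$ and a cochain $e\in C^{m-1}(M;\Gamma)$ such that $f_0\simeq v\#e$.

\emph{Step 4: the Hopf invariants.} We have no bound on $e$. However, Lemma~\ref{le:hopf}(iii) gives $|o(v)|\lesssim L^m$, so by \eqref{eq:obs}
\begin{equation*}
|\delta e|=|o(f_0)-o(v)|\lesssim L^m.
\end{equation*}
The coboundary $\delta$ is a fixed homomorphism between finitely generated abelian groups. Hence there is a cochain $e'$ with $\delta e'=\delta e$ and $|e'|\lesssim L^m$. By Lemma~\ref{le:hopf}(iii) again, $v':=v\#e'$ can be taken $CL$-Lipschitz. It satisfies $o(v')=d\tau\,\mathbf 1_{\Delta_0}$.

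We extend $w\circ v'$ to a map $g\colon M\to N$. On each $m$-simplex other than $\Delta_0$, Theorem~\ref{th:null} for $W$ gives a $CL$-Lipschitz extension. On $\Delta_0$ we use Proposition~\ref{pr:fill} if $N$ has large cohomology, and Theorem~\ref{th:null} for $N$ otherwise. In both cases
\begin{equation*}
\En_1(g)\lesssim\Theta(f).
\end{equation*}
The maps $g$ and $f$ are homotopic on $M^n$, so $g^*=f^*$ on $H^n$. This proves the first assertion of the theorem.

\emph{Step 5: the homotopy class.} Assume now that $b_1(M)=0$. Then $H^{m-1}(M;\Gamma)\cong H_1(M;\Gamma)$ is finite. By adding to $e'$ one of finitely many cocycles, we can arrange in Step~4 that $e-e'$ is a coboundary. Then $g$ and $f$ are homotopic on $M^{m-1}$, and so
\begin{equation*}
f\simeq g\#\xi\qquad\text{for some }\xi\in\pi_m(N).
\end{equation*}
The two maps have the same degree, so $\xi$ has degree zero. By the exact sequence of the pair $(W\cup_\tau e^m,W)$, the classes of degree zero form the subgroup $w_*\pi_m(W)$.

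It suffices to show that $\xi$ can be chosen with $|\xi|\lesssim|d|$. Indeed, Lemma~\ref{le:hopf}(i) then gives $\|\xi\|\lesssim L$, and inserting $\xi$ into a simplex other than $\Delta_0$ costs energy $O(L^m)$. For $n\geq3$ the group $\pi_m(W)$ is finite, and we are done.

Let $n=2$. The Whitehead products $[x,y]$, with $x\in\pi_2(N)$ and $y\in\pi_3(N)$, generate a subgroup of finite index in $w_*\pi_4(W)$. The classes $\xi'$ with $g\#\xi'\simeq g$ form a subgroup of $\pi_4(N)$. We claim that
\begin{equation}\label{eq:stab}
g\#\bigl(2d\,[x,y]\bigr)\simeq g\qquad\text{for all }x\in\pi_2(N),\ y\in\pi_3(N).
\end{equation}
Granting this, write $\xi$ as an element of a fixed finite set plus an integer combination of finitely many fixed products $[x,y]$. Reducing the coefficients modulo $2d$ gives $|\xi|\lesssim|d|$.

It remains to prove \eqref{eq:stab}. Let $a\in H^2(N;\Z)$ be Poincar\'e dual to $x\in\pi_2(N)=H_2(N;\Z)$, and put $X:=M\times[0,1]$. By Steenrod's theorem \cite{S47}, an integral class of degree three on a five-dimensional complex is induced by a map to $\Sp^3$ if its image under $\mathrm{Sq}^2$ vanishes. This holds for every class divisible by two. So there is a map $h\colon(X,\partial X)\to(\Sp^3,*)$ that pulls back the generator of $H^3(\Sp^3)$ to the cross product of $2g^*a$ with the generator of $H^1([0,1],\{0,1\})$. Consider
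\begin{equation*}
\Psi\colon(X,\partial X)\to(N\times\Sp^3,N\vee\Sp^3),\qquad\Psi(z,t):=(g(z),h(z,t)).
\end{equation*}
The target pair is $4$-connected. Its fifth homotopy and homology groups are both isomorphic to $H_2(N;\Z)$. Its boundary homomorphism sends $x$ to $\pm[x,\iota_3]$, where $\iota_3$ is the inclusion of $\Sp^3$. For every $a'\in H^2(N;\Z)$,
\begin{equation*}
\langle g^*a'\smile2g^*a,[M]\rangle=2d\,\langle a',x\rangle.
\end{equation*}
Since $H_2(N;\Z)$ is free, this shows that $\Psi_*[X,\partial X]=\pm2d\,x$.

Deform $\Psi$, relative to $\partial X$, so that it maps $M^3\times[0,1]$ into $N\vee\Sp^3$. We obtain a homotopy in $N\vee\Sp^3$ from $g|_{M^3}$ to itself. The obstructions to extending it over the cells $\Delta\times[0,1]$ sum to $\pm2d\,[x,\iota_3]$. Hence $g\simeq g\#(\pm2d\,[x,\iota_3])$ as maps into $N\vee\Sp^3$. Composing with $\mathrm{id}\vee y\colon N\vee\Sp^3\to N$ gives \eqref{eq:stab}.
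\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM24} A.~Berdnikov, L.~Guth and F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2; arXiv:2207.12347.

\bibitem{BM22} A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent. Math. \textbf{229} (2022), 1055--1100; arXiv:1912.00590.

\bibitem{B20} F.~Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. \textbf{219} (2020), 507--651.

\bibitem{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{BBM05} J.~Bourgain, H.~Brezis and P.~Mironescu, \emph{Lifting, degree, and distributional Jacobian revisited}, Comm. Pure Appl. Math. \textbf{58} (2005), 529--551.

\bibitem{BBN05} J.~Bourgain, H.~Brezis and H.-M.~Nguyen, \emph{A new estimate for the topological degree}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 787--791.

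\bibitem{BrM18} H.~Brezis and P.~Mironescu, \emph{Gagliardo--Nirenberg inequalities and non-inequalities: the full story}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1355--1376.

\bibitem{CLMS93} R.~Coifman, P.-L.~Lions, Y.~Meyer and S.~Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

\bibitem{CET94} P.~Constantin, W.~E and E.~S.~Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem{G99} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, Boston, 1999.

\bibitem{HP25} S.~Heikkil\"a and P.~Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, Ann. of Math. (2) \textbf{201} (2025); arXiv:2302.11440.

\bibitem{H55} P.~J.~Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. \textbf{30} (1955), 154--172.

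\bibitem{M79} T.~J.~Miller, \emph{On the formality of $(k-1)$-connected compact manifolds of dimension less than or equal to $4k-2$}, Illinois J. Math. \textbf{23} (1979), 253--258.

\bibitem{PS23} W.~Park and A.~Schikorra, \emph{Quantitative estimates for fractional Sobolev mappings in rational homotopy groups}, arXiv:2207.04207.

\bibitem{P19} E.~Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. (2) \textbf{189} (2019), 863--883.

\bibitem{R98} T.~Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{SVS20} A.~Schikorra and J.~Van Schaftingen, \emph{An estimate of the Hopf degree of fractional Sobolev mappings}, Proc. Amer. Math. Soc. \textbf{148} (2020), 2877--2891; arXiv:1904.12549.

\bibitem{S47} N.~E.~Steenrod, \emph{Products of cocycles and extensions of mappings}, Ann. of Math. (2) \textbf{48} (1947), 290--320.

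\bibitem{S93} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, Princeton, 1993.

\bibitem{VS20} J.~Van Schaftingen, \emph{Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps}, Adv. Nonlinear Anal. \textbf{9} (2020), 1214--1250; arXiv:1811.01706.

\bibitem{W47} J.~H.~C.~Whitehead, \emph{An expression of Hopf's invariant as an integral}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 117--123.

\end{thebibliography}

\end{document}
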